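\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[MME for time changes of frame flows]{Measures of maximal entropy for time changes of hyperbolic frame flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\lab}{\mathsf m}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We study the frame flow of a closed hyperbolic manifold $M$ of dimension at least three, with an arbitrary H\"older potential. We prove that, with at most one exception, every ergodic equilibrium state of positive entropy is carried by a proper totally geodesic subspace with non-elementary stabilizer. The exceptional state has full support. Hence, if $\pi_1(M)$ has no Fuchsian subgroup, every H\"older time change of the frame flow has a unique measure of maximal entropy. In the other direction, a closed totally geodesic submanifold of dimension at least two gives H\"older time changes with several measures of maximal entropy, and real-analytic ones when its dimension is at least four. For arithmetic $M$ this is an exact criterion. The potential is not required to be constant on the fibers of the frame bundle, or to satisfy any Bowen property, oscillation bound or pressure gap.
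\end{abstract}

\maketitle

\section{Introduction}

A transitive Anosov flow has exactly one measure of maximal entropy (MME), this measure has full support, and both facts survive every H\"older time change \cite{BR75, PP90}. One way to understand such a theorem is to see what goes wrong when a hypothesis is removed. Kucherenko and Thompson \cite{KT20} removed the H\"older condition. Over the full shift, they built continuous roof functions which push all the MMEs of the suspension flow into a prescribed subshift of finite type of positive entropy. Later work \cite{IV21, KT21, CMR26} showed that continuous time changes are very flexible. In all these examples, non-uniqueness is paid for with regularity. Here we keep the regularity, give up uniform hyperbolicity, and identify the obstruction to uniqueness which then appears.

We work with the frame flow of a closed hyperbolic manifold $M=\Gamma\backslash\Hy^n$, $n\ge3$. This is a partially hyperbolic extension of the geodesic flow by the group $SO(n-1)$. Our main result, Theorem \ref{main}, concerns an arbitrary H\"older potential on the frame bundle. It says that all but at most one of the ergodic equilibrium states of positive entropy are carried by proper totally geodesic subspaces of $\Hy^n$ with non-elementary stabilizer in $\Gamma$. The remaining state, if there is one, has full support. The same holds for each time-$t$ map. So if no such subspace exists, as for the Weeks manifold, then every H\"older time change has a unique MME. Theorem \ref{several} shows that the obstruction is real: a closed totally geodesic submanifold of dimension at least two yields H\"older time changes with as many ergodic MMEs as we like. For arithmetic manifolds the two theorems are exact converses (Corollary \ref{iff}).

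It was observed in \cite{KT20} that orbit equivalence does not preserve uniqueness of the MME. In Theorem \ref{several} the time change can be real-analytic once the submanifold has dimension at least four, although the original flow is homogeneous and exponentially mixing. In dimension three, whether uniqueness survives all H\"older time changes depends on the lattice. It cannot be read off from the local structure of the flow, which is the same for every $M$.

Spatzier and Visscher \cite{SV18} proved uniqueness of equilibrium states for many frame flows in negative curvature, for H\"older potentials which are constant on the fibers. They expected uniqueness for a larger class of potentials, and noted that this is a much harder problem. The recent results for frame flows in \cite{LWW26, Wu26} also concern potentials constant on the fibers. In more general partially hyperbolic settings, Climenhaga, Pesin and Zelerowicz \cite{CPZ20} assume the Bowen property along center-stable leaves. Carrasco and Rodriguez Hertz \cite{CRH24} treat the geometric potential and potentials constant along the center, and they show that the leaf measures used in these constructions need not exist for a general smooth potential. The difficulty is that two frames over the same geodesic stay a constant distance apart, so their Birkhoff sums can separate linearly. The condition that excludes this is what we remove.

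Our proof starts from a given equilibrium state $\mu$ and uses only that it maximizes the free energy. We first show that the conditional law of the future depends on the present frame in a H\"older way, in probability. Next suppose that the stable and unstable conditional measures of $\mu$ do not lie in proper subspheres. Then the holonomy around small rectangles makes the frame diffuse in the center direction. This lets us steer any orbit onto a $\mu$-typical orbit of length $T$ at a cost of $o(\log T)$ in free energy, and two different states with this property would raise the pressure. If instead the conditional measures lie in proper subspheres, we show that these spheres are algebraic, so that a single $\Gamma$-orbit of spheres carries $\mu$.

Several of the tools have a history. Lemma \ref{invariance} is a case of Ledrappier's invariance principle \cite{Led86}. Rectangle holonomy is the basic device of Brin and Dolgopyat \cite{Dol02}, and it is combined with conditional entropy in \cite{Wu26}. Deducing approximate invariance from a small entropy increment goes back to the theory of random walks on groups \cite{KV83}. That a gluing cost of $o(\log T)$ forces uniqueness is an idea of Pavlov \cite{Pav19}. Our use of Liouville's inequality is modeled on effective closing lemmas \cite{EMV09}. The proof of Theorem \ref{several} is a renewal estimate in the spirit of \cite{Hof77, KT20}.

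Some questions remain. We do not classify equilibrium states of zero entropy, which play no role for time changes. We do not know whether a non-arithmetic manifold whose Fuchsian subgroups all have infinite covolume must have a H\"older time change with several MMEs. It would also be interesting to treat variable curvature and higher rank, where the horospheres are no longer expanded conformally.

\section{Preliminaries}

\subsection{Frame flows}\label{s.frames}
Fix $n\geq 3$ and a basis $e_+,e_1,\dots,e_{n-1},e_-$ of $\R^{n+1}$. We use the Lorentz form for which the $e_i$ are orthonormal, the vectors $e_\pm$ are null and orthogonal to the $e_i$, and $(e_+,e_-)=-1$. Let $G$ be the identity component of its isometry group. Norms and orthogonal projections refer to the Euclidean structure in which the basis is orthonormal. We identify $\partial\Hy^n$ with the set of unit vectors in the positive light cone.

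Let $K_0=SO(n-1)$ be the stabilizer of $e_+$ and $e_-$. Let $A=\{a_t\}$, where $a_te_\pm=e^{\pm t}e_\pm$ and $a_te_i=e_i$. For $b\in\R^{n-1}$ define $u^+(b)=\exp X^+(b)$ by
\begin{equation}\label{unip}
e_-\mapsto e_-,\qquad e_i\mapsto e_i+b_ie_-,\qquad e_+\mapsto e_++b+\tfrac12|b|^2e_-.
\end{equation}
Define $u^-(c)=\exp X^-(c)$ by exchanging $e_+$ and $e_-$, and call the resulting groups $U^\pm$. Then $a_{-t}u^\pm(b)a_t=u^\pm(e^{\pm t}b)$, and the brackets $[X^-(c),X^+(b)]$ span the Lie algebra of $K_0A$.

Let $\Gamma<G$ be a torsion-free cocompact lattice. The oriented frame bundle of $M=\Gamma\backslash\Hy^n$ is $X=\Gamma\backslash G$, and the \emph{frame flow} is right multiplication by $a_t$. The geodesic of a frame $g\in G$ has endpoints $[ge_\pm]$. Exponential mixing \cite{KM96}, applied to two bump functions, has the following consequence:
\begin{equation}\label{mixing}
\begin{gathered}
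\text{if $y,y'\in X$, $\delta<\tfrac12$ and $t\ge C\log(1/\delta)$, then}\\
\text{$\dist(yu^+(b)a_t,y')\le\delta$ for some $|b|\le\delta$.}
\end{gathered}
\end{equation}
Here and below, $C$ denotes a large constant which may change from line to line.

We call a subgroup of $\Gamma$ \emph{Fuchsian} if it is non-elementary and preserves a totally geodesic subspace $\cP\subsetneq\Hy^n$. A measure on $X$ is \emph{confined} if there is such a $\cP$, with non-elementary stabilizer $\Gamma_\cP<\Gamma$, so that almost every frame has a lift with both endpoints in the limit set of $\Gamma_\cP$. Almost every geodesic then runs in the convex core of $\Gamma_\cP\backslash\cP$. When this quotient is compact, we call it a \emph{closed totally geodesic submanifold} of $M$.

\subsection{Time changes}\label{s.time}
Given a continuous $\rho:X\to(0,\infty)$, the \emph{time change by $\rho$} runs along the orbits of the frame flow at speed $1/\rho$. Its invariant measures are the normalizations of $\rho\,d\nu$, with $\nu$ invariant for the frame flow. By Abramov's formula their entropy is $h_\nu/\int\rho\,d\nu$. Thus its MMEs correspond to the equilibrium states of $-h\rho$, where $h>0$ is determined by $P(-h\rho)=0$; see \cite{PP90, KT20}. These equilibrium states have positive entropy. They exist because the entropy of a smooth flow is upper semi-continuous \cite{New89}, and their ergodic components are again equilibrium states.

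\subsection{A symbolic model}\label{s.model}
Fix $t_0>0$ and a H\"older potential $\varphi$ for the map $a_{t_0}$. The suspension of this map with constant roof $t_0$ is the \emph{extended flow} $(y,s)\mapsto(ya_t,s+t)$ on $X\times\R/t_0\Z$. Put $K=K_0\times\R/t_0\Z$. We give $K$ a bi-invariant metric, write $|k|$ for the distance to the identity, and write $B(s)$ for the ball $\{|k|\le s\}$.

By Bowen \cite{Bow73}, the geodesic flow is a finite-to-one H\"older factor of a suspension, with H\"older roof $r_0>0$, over a transitive subshift of finite type $(\Sigma,\sigma)$. Generic points have a single preimage. The symbols correspond to rectangles, which we take to be small. Lift each rectangle to $G/K_0$, and choose a frame $g_i$ over a point of the $i$th lift. A sequence $x\in\Sigma$ then determines a geodesic in $\Hy^n$ through the lift of the rectangle $x_0$. Its endpoints $\xi^+(x)$ and $\xi^-(x)$ are H\"older functions of $x_{\ge0}$ and $x_{\le0}$ respectively. They map each cylinder $\{x_0=i\}$ onto a set with non-empty interior.

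This geodesic carries a unique frame of the form $g(x)=g_{x_0}u^-(c)u^+(b)$, and $c$ depends only on $x_{\le0}$. So $g(y)\in g(x)U^+$ whenever $x_{\le0}=y_{\le0}$. We can write
\begin{equation}\label{cocycle}
g(x)=\gamma(x_0,x_1)\,g(\sigma x)\,\kappa(x)a_{-r(x)},\qquad \gamma(x_0,x_1)\in\Gamma,\quad \kappa(x)\in K_0,
\end{equation}
where $r$ is cohomologous to $r_0$. Since $K_0A$ normalizes $U^+$, both $\kappa(x)$ and $r(x)$ depend only on $x_{\le1}$. We map $K_0A$ onto $K$ by $\kappa a_{-r}\mapsto(\kappa,r)$, and let $\tau(x)=(\kappa(x),r(x))\in K$. The cocycles generated by $\gamma$ and $\tau$ are denoted by $\gamma_t(x)$ and $\tau_t(x)$, so that $\xi^\pm(x)=\gamma_t(x)\xi^\pm(\sigma^tx)$ for $t\in\Z$. Define
\[
F:\Sigma\times K\to\Sigma\times K,\qquad F(x,k)=(\sigma x,\tau(x)k).
\]
The map $(x,k',s)\mapsto(\Gamma g(x)k',s)$ sends $F$ to the extended flow for time $r(x)$. Hence the extended flow is a finite-to-one factor of a suspension over $F$.

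Spread $\varphi$ along the orbits of the extended flow with a bump function in $s$, subtract the pressure, and integrate up to time $r(x)$. This gives a H\"older function $\psi$ on $\Sigma\times K$ with $P(\psi)=0$. Finite-to-one factor maps preserve entropy, so distinct ergodic equilibrium states of $\varphi$ lift to distinct ergodic equilibrium states of $\psi$. A lift has positive entropy if the original state does, and the original state has full support if a lift does. By Sinai's argument \cite[Proposition 1.2]{PP90} we may assume that $\psi$ depends only on $(x_{\le0},k)$. The argument applies because $F^{-t}$, for $t>0$, multiplies $k$ by a function of $x_{\le 0}$.

Choose $\theta\in(0,1)$ so that $\xi^\pm$, $g$ and $\tau$ are Lipschitz for the usual metric with base $\theta$ on $\Sigma$. If $x_{\ge0}=y_{\ge0}$, then
\[
g(y)=g(x)\,u^-(c(x,y))\hol(x,y),\qquad \hol(x,y)\in K_0A,
\]
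and both $|c(x,y)|$ and $|\hol(x,y)|$ are at most $C|\xi^-(x)-\xi^-(y)|$. We also regard $\hol(x,y)$ as an element of $K$. By \eqref{cocycle}, for $t\ge0$,
\begin{equation}\label{hol}
\begin{aligned}
\hol(x,y)&=\tau_t(x)^{-1}\hol(\sigma^tx,\sigma^ty)\,\tau_t(y),\\
c(\sigma^tx,\sigma^ty)&=e^{-S_tr(x)}\kappa_t(x)\,c(x,y),
\end{aligned}
\end{equation}
where $\kappa_t$ is the $K_0$-component of $\tau_t$. In particular, $\tau_t(x)^{-1}\tau_t(y)$ is within $C\theta^t$ of $\hol(x,y)$.

A \emph{state} is a pair $z=(x_{\le0},k)$, and $Z$ is the space of states. Let $d(z,z')=\theta^N+|k^{-1}k'|$, where $N$ is the number of final letters on which the two pasts agree. Then $\psi$ is $\alpha$-H\"older on $Z$ for some $\alpha\in(0,1]$. If a word $w$ may follow $z$, we write $z\cdot w$ for the state obtained by appending $w$ and updating $k$ by $\tau$. We write $S\psi(z,w)$ for the sum of $\psi(z\cdot w_1\cdots w_t)$ over $0\le t<|w|$. Right translation by $K$ commutes with $z\mapsto z\cdot w$. Summing a geometric series gives
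\begin{equation}\label{lip}
d(z\cdot w,z'\cdot w)\le C\,d(z,z')\quad\text{for all $w$, whenever }d(z,z')<1.
\end{equation}

\begin{lem}\label{connect}
For $z,z'\in Z$ and $\delta<\frac12$ there is a word $w$ with $|w|\le C\log(1/\delta)$ and $d(z\cdot w,z')\le\delta$.
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. Fix a unit tangent vector with a single preimage in the suspension, lying strictly between the base and the roof over some $x^0\in\Sigma$. Let $v$ be a word of length $O(\log(1/\delta))$ which may follow $x^0_0$ and ends with the last $\lceil C\log(1/\delta)\rceil$ letters of $z'$. Choose $k^0$ so that $(x^0_{\le0},k^0)\cdot v$ has the same $K$-coordinate as $z'$. By \eqref{hol} it is enough to reach a state whose last letter is $x_0^0$, and whose backward endpoint and $K$-coordinate are within $\delta/C$ of $\xi^-(x^0)$ and $k^0$. We can then append $v$.

The frames with past $z$ contain a ball of uniform radius in a $U^+$-orbit. By \eqref{mixing}, the extended flow takes one of them, in time $O(\log(1/\delta))$, to within $\delta/C'$ of the point determined by $k^0$ over the fixed vector. Here $C'$ is any given constant, and we use the freedom in $t$ to match the circle coordinate. By compactness and uniqueness of the preimage, the current letter of this orbit is $x^0_0$. The backward endpoint and the $K$-coordinate are smooth functions in this flow box, so they are as required.
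\end{proof}

\subsection{Random words}
We write $H$ for Shannon entropy, $I$ for mutual information, $\KL$ for relative entropy, and $\|\cdot\|$ for the total variation norm. We use Pinsker's inequality $\|\nu-\nu'\|^2\le2\KL(\nu\,|\,\nu')$ and Fano's inequality \cite{CT06}. We also use that $\nu$ and $\nu'$ can be coupled to agree outside an event of probability $\frac12\|\nu-\nu'\|$.

The \emph{free energy} of a random word $w$ following a fixed state $z$ is
\[
\cF(z,w)=H(w)+\E\,S\psi(z,w).
\]
If $w$ is a concatenation of random words $w^1,\dots,w^J$, then the pieces are determined by $w$ and their lengths. Hence
\begin{equation}\label{concat}
H(w)\ge\sum_i H(w^i\mid w^1,\dots,w^{i-1})-\sum_iH(|w^i|).
\end{equation}

\begin{lem}\label{test}
Let $T,\ell\ge1$. There is a state $z$ such that $\cF(z,w)<1+\log\ell$ for every random word $w$ whose length lies in $[1,T]$ and takes at most $\ell$ values.
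\end{lem}

\begin{proof}
Suppose not. The free energy is at most $\log\sum_we^{S\psi(z,w)}$, the sum being over the possible values of $w$. So for every $z$ there is $t(z)\in[1,T]$ with $\sum_{|w|=t(z)}e^{S\psi(z,w)}\ge e$. Concatenating $j$ times gives distinct words, with lengths in $[j,jT]$, of total weight at least $e^j$. Those of some one length have weight at least $e^j/(jT)$, and they define separated orbits of $F$. Letting $j\to\infty$ gives $P(\psi)\ge1/T$, a contradiction.
\end{proof}

An $F$-invariant measure $\mu$ defines a stationary process of states $z_t=(x_{\le t},k_t)$. It is determined by the law of $z_0$, which we also call $\mu$. Let $p_N(z)$ be the law of $x_1\cdots x_N$ given $z_0=z$, for $N\le\infty$. Let $\nu^+_x$ be the law of $\xi^+(x)$ given $x_{\le0}$, and $\nu^-_x$ the law of $\xi^-(x)$ given $x_{\ge0}$.

We need a second $K$-coordinate, adapted to negative time. For each symbol fix a past that may precede it. Let $x^*$ be $x$ with its past replaced by the one fixed for $x_0$, and put $k^+=\hol(x,x^*)^{-1}k$. By \eqref{hol}, $F$ multiplies $k^+$ on the left by $\hol((\sigma x)^*,\sigma(x^*))\,\tau(x^*)$, which depends only on $x_{\ge0}$.

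\begin{lem}\label{invariance}
For every invariant $\mu$ we have $H(x_1\cdots x_N\mid z_0)=Nh_\mu$. The future $x_{>0}$ is independent of $k_0$ given $x_{\le0}$, and the past $x_{<0}$ is independent of $k_0^+$ given $x_{\ge0}$.
\end{lem}

\begin{proof}
A compact group extension adds no entropy \cite{Bow71}, so $h_\mu=H(x_1\mid x_{\le0})$. Given $\eps>0$, choose a continuous positive probability vector $q(z,\cdot)$ with $-\E\log q(z_0,x_1)\le H(x_1\mid z_0)+\eps$. Let $\hat k$ be a fine enough finite-valued approximation of $k_0$. Then $(x_{\le t},\hat k)$ determines $z_t$ with the same accuracy for every $t\ge0$, and so
\[
Nh_\mu-H(\hat k)\le\sum_{t<N}H(x_{t+1}\mid x_{\le t},\hat k)\le N\big(H(x_1\mid z_0)+2\eps\big).
\]
Thus $H(x_1\mid z_0)=h_\mu$. The chain rule gives the first two claims. The third follows in the same way from $F^{-1}$ and the coordinate $k^+$.
\end{proof}

\section{Main Results}

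Throughout, $M=\Gamma\backslash\Hy^n$ is a closed oriented hyperbolic manifold with $n\ge3$.

\begin{thm}\label{main}
Let $\varphi:X\to\R$ be H\"older continuous. Consider either the frame flow or one of the maps $a_{t_0}$ with $t_0>0$. At most one ergodic equilibrium state of $\varphi$ has positive entropy and is not confined. Such a state has full support, and in the case of the flow it is weakly mixing.

In particular, if $\Gamma$ has no Fuchsian subgroup, then every H\"older time change of the frame flow has a unique MME, and this MME has full support.
\end{thm}

The last hypothesis is often satisfied when $n=3$. Suppose that the invariant trace field of $\Gamma$ has no proper subfield other than $\Q$, and that the invariant quaternion algebra ramifies at a real place. Then $\Gamma$ has no purely hyperbolic element \cite[Theorem 5.3.1]{MR03}, and so no Fuchsian subgroup. The Weeks manifold is an example. The next result shows that confined states cannot be left out of Theorem \ref{main}.

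\begin{thm}\label{several}
Suppose $M$ has a closed totally geodesic submanifold of dimension $m+1$, where $1\le m\le n-2$, and let $J\ge1$. There are disjoint compact invariant submanifolds $Y_1,\dots,Y_J\subsetneq X$, each of topological entropy $m$, and a positive function $\rho$, with the following property. The MMEs of the time change by $\rho$ are exactly the invariant measures of entropy $m$ on $Y_1\cup\dots\cup Y_J$. The function $\rho$ can be chosen of class $C^\beta$ for any given $\beta<m$, and real-analytic if $m\ge3$.
\end{thm}

\begin{cor}\label{iff}
If $M$ is arithmetic, the following are equivalent.
\begin{enumerate}
\item Every H\"older time change of the frame flow has a unique MME.
\item $M$ has no closed totally geodesic submanifold of dimension between $2$ and $n-1$.
\item $\Gamma$ has no Fuchsian subgroup.
\end{enumerate}
\end{cor}

\begin{proof}
The two theorems give (3)$\Rightarrow$(1)$\Rightarrow$(2). For (2)$\Rightarrow$(3), recall that $\Gamma$ is commensurable with the image of $\mathbf G(\Z)$, for a $\Q$-anisotropic group $\mathbf G$ such that $\mathbf G(\R)^0$ maps onto $G$ with compact kernel. The Zariski closure $\mathbf H$ of the preimage in $\mathbf G(\Z)$ of a Fuchsian subgroup is an anisotropic $\Q$-group. So it is reductive, and $\mathbf H(\Z)$ is cocompact in $\mathbf H(\R)$ \cite{BHC62}. The image of $\mathbf H(\R)^0$ in $G$ is reductive and non-elementary, and it preserves a proper totally geodesic subspace. It therefore acts transitively on the smallest such subspace \cite{Mos55}, which has dimension at least $2$ and projects to a closed submanifold.
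\end{proof}

Call an $F$-invariant measure \emph{spanning} if, for almost every $x$, the support of $\nu^+_x$ and the support of $\nu^-_x$ each span $\R^{n+1}$. Theorem \ref{main} rests on two propositions.

\begin{prop}\label{unique}
The potential $\psi$ has at most one spanning ergodic equilibrium state, and such a state has full support.
\end{prop}

\begin{prop}\label{confined}
If an ergodic equilibrium state of $\psi$ has positive entropy and is not spanning, then its image on $X$ is confined.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
For the map $a_{t_0}$, lift the equilibrium states as in \S\ref{s.model} and apply the two propositions.

Now let $\nu$ be an ergodic equilibrium state for the flow which has positive entropy and is not confined, and let $t_0>0$. The ergodic components of $\nu$ for $a_{t_0}$ are flow translates of one another. They are equilibrium states for $\int_0^{t_0}\varphi(\,\cdot\,a_t)\,dt$, they have positive entropy, and they are not confined. So they all equal the unique state with these properties. Hence $\nu$ is unique and has full support. It is ergodic for every $a_{t_0}$, and thus weakly mixing. The statement on time changes follows from \S\ref{s.time}.
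\end{proof}

We prove Proposition \ref{unique} in \S\S\ref{s.reg}--\ref{s.glue}, Proposition \ref{confined} in \S\ref{s.conf}, and Theorem \ref{several} in \S\ref{s.several}.

\subsection{The law of the future}\label{s.reg}
Let $\mu$ be any equilibrium state of $\psi$, so that $h_\mu+\int\psi\,d\mu=0$. The following lemma replaces the Gibbs property.

\begin{lem}\label{regular}
There is $c_0>0$ with the following property. If $z$ and $z'$ are random states, each with law $\mu$, then for all $N$ and all small $\delta$,
\[
\E\Big[\mathbf 1_{\{d(z,z')\le\delta\}}\,\|p_N(z)-p_N(z')\|\Big]\le N\delta^{c_0}.
\]
\end{lem}

\begin{proof}
Let $(Y,z_0)$ be any pair of random states such that $z_0$ has law $\mu$ and $d(Y,z_0)\le\delta$. Given the pair, let $x_1$ have law $p_1(z_0)$. We first bound
\[
\eps=I(x_1;z_0\mid Y)=H(x_1\mid Y)-h_\mu.
\]

Define a Markov chain starting from $\zeta_0$ with law $\mu$. Given $\zeta_t$, draw $Y_t$ from the law of $Y$ given $z_0=\zeta_t$. Then draw $\zeta_t'$ from the law of $z_0$ given $Y=Y_t$, draw a letter $w_{t+1}$ from $p_1(\zeta'_t)$, and put $\zeta_{t+1}=\zeta_t'\cdot w_{t+1}$. Every $\zeta_t$ has law $\mu$, and $d(\zeta_t,\zeta_t')\le2\delta$. By \eqref{lip}, the state $\zeta_0\cdot w_1\cdots w_t$ is within $Ct\delta$ of $\zeta_t$. Also $H(w_1\cdots w_T\mid\zeta_0)\ge T(h_\mu+\eps)$.

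So for some value $\zeta$ of $\zeta_0$, the word $w_1\cdots w_T$ has free energy at least $T\eps-CT(T\delta)^\alpha$. By Lemma \ref{connect} we can get within $\delta$ of $\zeta$ from any state and then use this random word. Lemma \ref{test} with $\ell=1$ gives
\[
T\eps-CT(T\delta)^\alpha-C\log(1/\delta)<1.
\]
Taking $T=\lceil\delta^{-1/2}\rceil$ yields $\eps\le\delta^{\alpha/3}$ for small $\delta$.

Now let $\nu$ be the law of $(z,z')$ restricted to $\{d(z,z')\le\delta\}$, and let $\nu_1,\nu_2\le\mu$ be its marginals. Give $(Y,z_0)$ the law which is the sum of $\frac12\nu$ and the diagonal copy of $\mu-\frac12\nu_2$. This law dominates $\frac12\nu$ plus the diagonal copy of $\frac12\nu_1$. Write $\bar p(Y)$ for the law of $x_1$ given $Y$. The triangle inequality and Pinsker's inequality give
\[
\int\|p_1(z)-p_1(z')\|\,d\nu\le2\,\E\|p_1(z_0)-\bar p(Y)\|\le2\sqrt{2\eps}.
\]
This is the case $N=1$. In general, couple the futures of $z$ and $z'$ optimally one letter at a time. Both states have law $\mu$ at every step, and by \eqref{lip} they remain within $C\delta$ until the letters first differ. So the lemma follows from the case $N=1$ after decreasing $c_0$.
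\end{proof}

\subsection{Rectangles}
From now until the end of \S\ref{s.glue}, $\mu$ is a spanning ergodic equilibrium state. We fix a small $\eta>0$ and let $\delta\to0$. With $\chi=\int r\,d\mu>0$, put
\[
j=\big\lceil(1+3\eta)\chi^{-1}\log(1/\delta)\big\rceil,\qquad\delta_1=\theta^{j/2}.
\]
Choose an integer $L>j$ of order $\log(1/\delta)$ with $\theta^L\le\delta^3$.

The \emph{label} of a state $z=(x_{\le0},k)$ is the random pair $\lab=(x_{-j}\cdots x_0,\,kV)$, where $V$ is independent and uniform on $B(\delta_1)$. Let $\mu_\lab$ be the law of $z$ given its label, when $z$ has law $\mu$. Two states with the same label are within $3\delta_1$ of each other.

A \emph{block} is drawn as follows. First draw a label $\lab$. Given $\lab$, draw independently a state $\zeta$ from $\mu_\lab$ and a pair $\omega=(\zeta',w)$, where $\zeta'$ has law $\mu_\lab$ and $w$ has law $p_\infty(\zeta')$. Let $x(\zeta,\omega)\in\Sigma$ be the past of $\zeta$ followed by $w$, and put
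\[
\tau[\zeta,\omega]=\tau_{2L}\big(\sigma^{-L}x(\zeta,\omega)\big).
\]

\begin{lem}\label{rectangle}
For every $\eps>0$ there are $D$ and $C_\eps$ such that the following holds for small $\delta$. Draw a label, and given it draw $\zeta_0,\dots,\zeta_D$ and $\omega_0,\dots,\omega_D$ independently as above. Put
\[
\Delta_{il}=\tau[\zeta_0,\omega_l]^{-1}\,\tau[\zeta_i,\omega_l]\,\tau[\zeta_i,\omega_0]^{-1}\,\tau[\zeta_0,\omega_0].
\]
With probability at least $1-\eps$ we can write $\Delta_{il}=\exp(\delta_2Y_{il})$, where
\[
\delta^{1+3.1\eta}\le\delta_2\le\delta^{1+2.9\eta},\qquad|Y_{il}|\le C_\eps,
\]
and every unit vector in the Lie algebra of $K$ is a linear combination of the $Y_{il}$ with coefficients bounded by $C_\eps$.
\end{lem}

\begin{proof}
Let $x^{il}=x(\zeta_i,\omega_l)$ and $\delta_2=\exp(-S_jr(\sigma^{-j}x^{00}))$. By the ergodic theorem, $\delta_2$ lies in the stated range with probability $1-o(1)$. Put $c_i=c(x^{00},x^{i0})$, and define $b_l$ by $g(x^{0l})=g(x^{00})u^+(b_l)$. By \eqref{hol}, the vectors $c_i/\delta_2$ are obtained from the vectors $c(\sigma^{-j}x^{00},\sigma^{-j}x^{i0})$ by one common rotation. They are therefore bounded, as are the $b_l$.

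The element $\tau_L(\sigma^{-L}x^{il})$ does not depend on $l$. So $\Delta_{il}$ is the conjugate by $\tau_L(\sigma^{-L}x^{00})$ of
\[
\tau_L(x^{0l})^{-1}\tau_L(x^{il})\,\tau_L(x^{i0})^{-1}\tau_L(x^{00}).
\]
By \eqref{hol} this is within $C\delta^3$ of $h_{il}=\hol(x^{0l},x^{il})\hol(x^{00},x^{i0})^{-1}$. Computing $g(x^{il})$ from $g(x^{00})$ along the two sides of the rectangle, we find that
\[
u^+(-b_l)u^-(c_i)\in U^-h_{il}U^+.
\]
Conjugating $X^-(c_i)$ by $u^+(-b_l)$ and taking the component in the Lie algebra of $K_0A$ gives
\[
h_{il}=\exp\big([X^-(c_i),X^+(b_l)]+O(\delta_2^2)\big).
\]
The bracket is bilinear and its values span. So it suffices to find $\lambda_0>0$ and $D$, independent of $\delta$, such that with probability at least $1-\eps/2$ every unit vector $v\in\R^{n-1}$ satisfies
\begin{equation}\label{span}
\max_l|\langle b_l,v\rangle|\ge\sqrt{\lambda_0}/C\quad\text{and}\quad\max_i|\langle c_i/\delta_2,v\rangle|\ge\sqrt{\lambda_0}/C.
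\end{equation}

For a measure $\nu$ on $\partial\Hy^n$, let $\lambda(\nu)$ be the least eigenvalue of $\int\xi\xi^{T}d\nu(\xi)$. The function $\lambda$ is concave, and it is Lipschitz for the total variation norm. Since $\mu$ is spanning, $\lambda(\nu_x^\pm)>0$ almost everywhere.

Given $\lab$, the points $\xi^+(x^{0l})$ are independent. By Lemma \ref{invariance} their common law is the conditional expectation of $\nu^+_x$ given $\lab$. By concavity and Markov's inequality, this law has $\lambda\ge3\lambda_0$ with probability at least $1-\eps/10$, for some $\lambda_0>0$ depending only on $\eps$ and $\mu$.

The points $\xi^-(\sigma^{-j}x^{i0})$ are also independent given $\lab$. Their common law is that of $\xi^-(y)$ given $\lab$, where $(x,k_0)$ has law $\mu$ and $y=\sigma^{-j}x$. Let $k^*=\tau_j(y^*)k^+_{-j}$. By \eqref{hol} we have $k_0=\hol(x,\sigma^j(y^*))k^*$, so $k^*$ is within $C\theta^j$ of $k_0$. Define $\lab^*$ in the same way as $\lab$, with $k^*$ in place of $k_0$. The laws of $(\xi^-(y),\lab)$ and $(\xi^-(y),\lab^*)$ differ by at most $C\theta^j/\delta_1=o(1)$. The variable $\lab^*$ is a function of $y_{\ge0}$, $k^+_{-j}$ and $V$. So by Lemma \ref{invariance}, the law of $\xi^-(y)$ given $\lab^*$ is the conditional expectation of $\nu^-_y$. After decreasing $\lambda_0$, it follows that the law of $\xi^-(y)$ given $\lab$ has $\lambda\ge2\lambda_0$ with probability at least $1-\eps/10-o(1)$.

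By the weak law of large numbers we can choose $D$ so that the empirical measures of both families of points have $\lambda\ge\lambda_0$, with probability at least $1-\eps/2$. The points of the first family are $[g(x^{00})u^+(b_l)e_+]$, and $g(x^{00})$ lies in a compact set. Applying the functional $\langle g(x^{00})^{-1}\,\cdot\,,v\rangle$ and using \eqref{unip} gives the first inequality in \eqref{span}. The second is obtained in the same way at $\sigma^{-j}x^{00}$.
\end{proof}

\subsection{Gaining a scale}
We now show that an orbit which is $\delta$-close to a typical orbit will, a little later, be much closer to another typical orbit.

\begin{lem}\label{gain}
If $\eta>0$ is small enough, then for every small $\delta$ there is $N\le\delta^{-13\eta}$ with the following property. Let $z$ and $\tilde z$ be random states such that $z$ has law $\mu$ and $d(z,\tilde z)\le\delta$. Given $(z,\tilde z)$, let $w$ have law $p_N(z)$. Then on an extension of the probability space there is a state $z'$ with law $\mu$ such that
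\[
d(\tilde z\cdot w,z')\le\delta^{1+\eta}
\]
with probability $1-o(1)$. The term $o(1)$ does not depend on the law of $(z,\tilde z)$.
\end{lem}

\begin{proof}
Put $R=\lceil\delta^{-12\eta}\rceil$, $N_0=2LR$ and $s=\delta^{1+\eta}/4$. Let $U$ be uniform on $B(s)$ and independent of everything else. For the stationary process, let $\mathcal G(z_0)$ be the law, given $z_0$, of the pair
\[
(x_{N_0-L+1}\cdots x_{N_0},\ k_{N_0}U).
\]
The group $K$ acts on such laws by right translation of the second coordinate. The main point is that, for any fixed $C_1$,
\begin{equation}\label{smooth}
\E\sup_{|v|\le C_1\delta}\|\mathcal G(z_0)v-\mathcal G(z_0)\|=o(1).
\end{equation}

\emph{Step 1: a chain of blocks.} Partition $Z$ into at most $\delta^{-C}$ Borel cells of diameter at most $2\delta^3$, on each of which the last $L$ letters are constant. Consider a block $(\zeta,\omega)$ with $\omega=(\zeta',w)$, and let $\zeta^-$ be the state $L$ steps before $\zeta$. The \emph{entrance} $q(\zeta)$ of the block is the cell of $\zeta^-$. Its \emph{exit} $q'(\omega)$ is the cell of $\zeta'\cdot w_1\cdots w_L$. Its \emph{word} consists of the last $L$ letters of $\zeta$ followed by $w_1\cdots w_L$. Both the entrance and the exit are distributed as the cell of a state with law $\mu$.

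Let $z_0$ have law $\mu$, and let $q_0$ be its cell. For $1\le i\le R$, draw the $i$th block conditioned to have entrance $q_{i-1}$, and otherwise independently of what came before. Let $q_i$ be its exit and let $\tau^{(i)}$ be its element $\tau[\zeta,\omega]$. Each of these blocks has the unconditioned law.

The words of the blocks are generated by running the stationary process for $L$ steps at a time and resampling the state between the runs. Each resampled state has law $\mu$. It moves by at most $C\delta^{c_1}$, for some $c_1>0$ independent of $\eta$. By \eqref{lip}, it is within $CR\delta^{c_1}$ of the state reached from $z_0$ by following the letters produced so far. Apply Lemma \ref{regular} to each of the $2R$ runs. We obtain a coupling of the concatenated words with the true future $x_1\cdots x_{N_0}$ of $z_0$, which fails with probability at most
\[
2RL(CR\delta^{c_1})^{c_0}.
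\]
This is $o(1)$ if $\eta$ is small. At the start of each block, the past of $\zeta^-$ and the true past share their last $L$ letters. So if the coupling succeeds, $k_{N_0}$ is within $CR\delta^3=o(s)$ of $\tau^{(R)}\cdots\tau^{(1)}k_0$.

Put $Y_i=\tau^{(i)}\cdots\tau^{(1)}k_0U$. The cell $q_R$ determines the last $L$ letters. Thus it suffices to prove \eqref{smooth} with $\mathcal G(z_0)$ replaced by the law $\mathcal G'(z_0)$ of $(q_R,Y_R)$ given $z_0$.

\emph{Step 2: an entropy increment.} Let $\Phi_i(q)$ be the law of $(z_0,Y_i)$ given $q_i=q$. This is a measure on $Z\times K$, and $K$ acts on the left on the second factor. Given $q_i$, the next block is independent of $(z_0,Y_i)$. Therefore
\begin{equation}\label{average}
\Phi_{i+1}(q_{i+1})=\E\big[\tau^{(i+1)}\Phi_i(q_i)\ \big|\ q_{i+1}\big].
\end{equation}
Let $\mathcal D_i=\E\KL(\Phi_i(q_i)\,|\,\mu\times\mathrm{Haar})\ge0$. Then $\mathcal D_0\le C\log(1/\delta)$. By \eqref{average} and invariance of Haar measure,
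\[
\mathcal D_i-\mathcal D_{i+1}=\E\KL\big(\tau^{(i+1)}\Phi_i(q_i)\,\big|\,\Phi_{i+1}(q_{i+1})\big).
\]
Hence there is $i_0<R$ for which this difference is at most $C\delta^{12\eta}\log(1/\delta)$. By the inequalities of Pinsker and Markov, a random block satisfies
\begin{equation}\label{step}
\big\|\tau[\zeta,\omega]\,\Phi_{i_0}(q(\zeta))-\Phi_{i_0+1}(q'(\omega))\big\|\le\delta^{5.5\eta}
\end{equation}
with probability $1-o(1)$.

\emph{Step 3: invariance in the center.} Fix $\eps>0$ and draw the $\zeta_i$ and $\omega_l$ of Lemma \ref{rectangle}. Every pair $(\zeta_i,\omega_l)$ is a random block. So with probability at least $1-\eps-o(1)$, the conclusion of that lemma holds and all these pairs satisfy \eqref{step}. Assume that this is the case. Put
\[
\Phi=\Phi_{i_0}(q(\zeta_0)),\qquad \mathsf n(v)=\|v\Phi-\Phi\|\quad(v\in K).
\]
Then $\mathsf n(vv')\le\mathsf n(v)+\mathsf n(v')$ and $\mathsf n(v^{-1})=\mathsf n(v)$. The factor $U$ gives $\mathsf n(v)\le C|v|/s$. Using \eqref{step} at the four corners of a rectangle gives $\mathsf n(\Delta_{il})\le4\delta^{5.5\eta}$.

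Let $v\in B(\delta^{1-\eta})$. We can write $v=\exp(\sum t_{il}\delta_2Y_{il})$ with $|t_{il}|\le C_\eps\delta^{-4.1\eta}$. Then $v$ is within $O(\delta^{2-2\eta}+\delta_2)=o(s)$ of the product of the elements $\Delta_{il}^{\lfloor t_{il}\rfloor}$. It follows that
\[
\mathsf n(v)\le O(\delta^{1.4\eta})+o(1)=o(1),
\]
uniformly in $v$. Let $\mathsf b$ be the uniform measure on $B(\delta^{1-\eta})$. Since $\eps$ was arbitrary, we have shown that
\[
\E\|\mathsf b*\Phi_i(q_i)-\Phi_i(q_i)\|=o(1)
\]
for $i=i_0$. The measure $\mathsf b$ is invariant under conjugation, so convolution with it commutes with translations. By \eqref{average} and convexity, the left side does not increase with $i$. So the same bound holds for $i=R$.

Left and right convolution with $\mathsf b$ agree. Disintegrating the law of $(z_0,q_R,Y_R)$ over $z_0$ instead of $q_R$, we obtain $\E\|\mathcal G'(z_0)*\mathsf b-\mathcal G'(z_0)\|=o(1)$. A right translation by $|v|\le C_1\delta$ changes $\mathcal G'(z_0)*\mathsf b$ by $O(\delta^\eta)$. This proves \eqref{smooth}.

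\emph{Step 4: the coupling.} Take $N=L+N_0$, and let $z_t=z\cdot w_1\cdots w_t$. By \eqref{lip}, the state $\tilde z\cdot w_1\cdots w_L$ is within $\theta^L$ of a right translate $z_Lv$, where $|v|\le C\delta$. Hence $\tilde z\cdot w$ is within $C\delta^3$ of $z_Nv$.

Condition on $(z,\tilde z,w_1\cdots w_L)$. This determines $z_L$ and $v$, and the rest of $w$ has law $p_{N_0}(z_L)$. Since $vU$ and $Uv$ have the same law, the pair formed by the last $L$ letters of $w$ and $k_NvU$ has law $\mathcal G(z_L)v$. Run the process a second time for $N_0$ steps from $z_L$. Let $z'$ be the final state, with $K$-coordinate $k'$, and let $U'$ be the associated copy of $U$. Then $z'$ has law $\mu$. By \eqref{smooth}, the two runs can be coupled so that, with probability $1-o(1)$, their last $L$ letters agree and $k_NvU=k'U'$. On this event $d(\tilde z\cdot w,z')\le2s+C\delta^3\le\delta^{1+\eta}$.
\end{proof}

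\subsection{Gluing}\label{s.glue}
Iterating Lemma \ref{gain} a bounded number of times lets us join a typical orbit at a small cost.

\begin{lem}\label{steer}
Let $\eps>0$ and let $T$ be large. For every $\tilde z\in Z$ and every integer $t\in[T,2T]$ there are a random word $w'w''$ following $\tilde z$ and a random state $z$ with law $\mu$ such that:
\begin{enumerate}
\item $|w'|\le T^{1/2}$, and $|w'|$ lies in a fixed interval of length $O(\log T)$;
\item $d(\tilde z\cdot w',z)\le T^{-2/\alpha}$, and given $(w',z)$ the word $w''$ has law $p_t(z)$;
\item $\cF(\tilde z,w'w'')\ge-\eps\log T$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\eta<\alpha/200$ for which Lemma \ref{gain} holds, and let $\eps'>0$. Put $\delta^{(i)}=T^{-\eps'(1+\eta)^i}$, and let $J$ be the first index with $\delta^{(J)}\le T^{-2/\alpha}$. It does not depend on $T$.

Draw $z^{(0)}$ from $\mu$, and use Lemma \ref{connect} to get within $\delta^{(0)}$ of it. Now suppose that the current state is within $\delta^{(i)}$ of a state $z^{(i)}$ with law $\mu$, where $i<J$. Append a word drawn from $p_{N_i}(z^{(i)})$, where $N_i\le T^{1/4}$ is given by Lemma \ref{gain} for $\delta=\delta^{(i)}$. That lemma provides a state $z^{(i+1)}$ with law $\mu$, which is within $\delta^{(i+1)}$ of the new current state with probability $1-o(1)$. On the exceptional event, append a word from Lemma \ref{connect} to get within $\delta^{(i+1)}$ of $z^{(i+1)}$. After $J$ rounds we have built $w'$, and we put $z=z^{(J)}$ and draw $w''$ from $p_t(z)$. This gives (1) and (2).

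By Lemma \ref{invariance}, the word drawn in round $i$ has conditional entropy at least $N_ih_\mu$ given the earlier pieces. By \eqref{lip}, its expected contribution to $S\psi$ is at least $N_i\int\psi\,d\mu-CN_i(\delta^{(i)})^\alpha$. The sum of these is at least $-o(1)$, and the same estimate holds for $w''$. The first connecting word costs at most $C\eps'\log T$, with $C$ independent of $\eps'$. The others have expected total length $o(\log T)$. The entropy of the lengths in \eqref{concat} is $O(\log\log T)$. So (3) holds if $\eps'$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Suppose that $\mu_1\ne\mu_2$ are spanning ergodic equilibrium states. Choose a continuous $f:Z\to\R$ with $\int f\,d\mu_1=-2$ and $\int f\,d\mu_2=2$. Let $T$ be large, and let $\Theta$ be uniform on the multiples of $\lceil T^{3/4}\rceil$ in $[T,2T]$. Starting from any state $\tilde z$, apply Lemma \ref{steer} with $\eps=1/10$ twice. Use first $\mu_1$ and $t=\Theta$, and then $\mu_2$ and $t=3T-\Theta$. Let $w=w_1'w_1''w_2'w_2''$ be the resulting word. Its length is at most $4T$ and takes $O(\log T)$ values.

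Along $w_1''$ and $w_2''$, the orbit of $\tilde z$ stays within $CT^{-2/\alpha}$ of a stationary orbit for $\mu_1$ and $\mu_2$ respectively. So by the ergodic theorem the following holds with probability $1-o(1)$. The average of $f$ is less than $-1$ on every final segment of $w_1''$ of length at least $T^{2/3}$, and it is greater than $1$ on every initial segment of $w_2''$ of length at least $T^{2/3}$. In that case the partial sums of $f$ along the orbit attain their minimum within $2T^{2/3}$ of the time $\Theta$.

Thus $\Theta$ can be recovered from $w$ with probability $1-o(1)$. Fano's inequality gives $I(\Theta;w)\ge(\frac14-o(1))\log T$. Since $H(w)=I(\Theta;w)+H(w\mid\Theta)$, Lemma \ref{steer} and \eqref{concat} give
\[
\cF(\tilde z,w)\ge\big(\tfrac14-\tfrac2{10}-o(1)\big)\log T,
\]
uniformly in $\tilde z$. This contradicts Lemma \ref{test}.

Now suppose that a spanning ergodic equilibrium state $\mu$ gives no mass to the ball of radius $2\delta$ about some $z^\circ\in Z$. Repeat the construction with $\mu_1=\mu_2=\mu$. This time insert after $w_1''$ a word of bounded length which leads to within $\delta$ of $z^\circ$. The orbit almost surely avoids the $\delta$-ball about $z^\circ$ along $w_1''$. So its first visit to this ball after time $T^{1/2}$ determines $\Theta$, and we reach the same contradiction. Hence $\mu$ has full support in $Z$. By invariance it has full support in $\Sigma\times K$.
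\end{proof}

\subsection{States which do not span}\label{s.conf}
Let $\mu$ be an ergodic equilibrium state of positive entropy which is not spanning. The frame flow is conjugate to its inverse by a right translation, and reversing the coding exchanges $\nu^+_x$ and $\nu_x^-$. So we may assume that, on a set of positive measure, the linear span $W(x)$ of the support of $\nu^+_x$ is a proper subspace of $\R^{n+1}$.

Conditioning on $x_1$ shows that $\gamma(x_0,x_1)W(\sigma x)\subset W(x)$ almost everywhere. By ergodicity $\dim W(x)$ is constant, and so
\begin{equation}\label{equiv}
W(x)=\gamma_t(x)W(\sigma^tx)\qquad(t\in\Z).
\end{equation}
The entropy is positive and the coding is finite-to-one, so $\nu^+_x$ has no atoms. Thus $3\le\dim W(x)\le n$. We measure the distance between two subspaces by the norm of the difference of their orthogonal projections, and we write $|\gamma|$ for word length in $\Gamma$.

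\begin{lem}\label{loops}
For almost every $x$ the following holds. Let $O\subset\partial\Hy^n$ be open with $\nu^+_x(O)>0$. For all large $k$ there is $\gamma\in\Gamma\setminus\{1\}$ such that
\[
|\gamma|\le Ck^6,\qquad\gamma O\cap O\ne\emptyset,\qquad\dist(\gamma W(x),W(x))\le e^{-k^{19}}.
\]
\end{lem}

\begin{proof}
Choose $\lambda_0>0$ so that a set of states of positive measure is \emph{good}, meaning that $\int\langle\xi,u\rangle^2d\nu_x^+\ge\lambda_0|u|^2$ for all $u\in W(x)$. Since $W(x)$ depends only on the past, we also write it as $W(z)$. We claim that if $z$ is good and $z'$ has the same last letter, then
\begin{equation}\label{close}
\|p_N(z)-p_N(z')\|\le\lambda_0\quad\Longrightarrow\quad\dist(W(z),W(z'))\le C\theta^N.
\end{equation}
Indeed, coupling the two futures shows that $\xi$ is within $C\theta^N$ of $W(z')$, outside a set of $\nu_x^+$-measure at most $\lambda_0/2$. Let $v\perp W(z')$ be a unit vector, and let $u$ be its projection to $W(z)$. Integrating $\langle\xi,u\rangle^2=\langle\xi,v\rangle^2$ off that set gives $\frac12\lambda_0|u|^2\le C\theta^{2N}$. The two dimensions are equal, so \eqref{close} follows.

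Partition $Z$ into at most $e^{Ck}$ cells of diameter at most $e^{-k}$, and write $q(z)$ for the cell of $z$. By the chain rule,
\[
\sum_{0\le i<k^4}I\big(x_{ik+1}\cdots x_{(i+1)k}\,;\,q(z_{k^5})\mid z_{ik}\big)\le Ck.
\]
By stationarity there is $t\in[k,k^5]$ with $I(x_1\cdots x_k;q(z_t)\mid z_0)\le Ck^{-3}$. Given $z_0$ and $q(z_t)$, let $x_1'\cdots x_t'$ be an independent copy of $x_1\cdots x_t$. After time $t$, continue both processes with the optimal letter-by-letter coupling. The second process $(z'_s)$ starts at $z_0$ and has the same law as the first, and $d(z_t,z'_t)\le e^{-k}$. We consider three quantities, each a function of $z_0$.
\begin{enumerate}
\item The distance between the conditional law of $(x_1\cdots x_k,\,x_1'\cdots x_k')$ and $p_k(z_0)\times p_k(z_0)$. By Pinsker's inequality its mean is at most $Ck^{-3/2}$.
\item The conditional probability that the letters differ at some time in $(t,t+k^6]$, or that $\|p_{k^{20}}(z_s)-p_{k^{20}}(z_s')\|>\lambda_0$ for some $s\in[t,t+k^6]$. By Lemma \ref{regular} and \eqref{lip}, its mean is at most $Ck^{26}e^{-c_0k}$.
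\item The conditional probability that no $z_s$ with $s\in[k^5,k^6]$ is good.
\end{enumerate}
The first two means are summable in $k$. By the ergodic theorem, almost surely the event in (3) occurs for only finitely many $k$. So all three quantities tend to $0$ for almost every $z_0$. Fix such a $z_0$.

Since $\nu^+_x$ has no atoms, there are two words of positive conditional probability whose cylinders are mapped by $\xi^+$ to disjoint subsets of $O$. For large $k$, with positive conditional probability, $x$ begins with the first word, $x'$ begins with the second, and the events in (2) and (3) do not occur. Take such an outcome and a good time $s\in[k^5,k^6]$, and put
\[
\gamma=\gamma_s(x)\gamma_s(x')^{-1}.
\]
Then $|\gamma|\le Ck^6$. As $x_s=x_s'$, the element $\gamma$ maps a point of the second subset of $O$ to a point of the first. Thus $\gamma\ne1$ and $\gamma O\cap O\neq\emptyset$. By \eqref{equiv} we have $W(x)=\gamma_s(x)W(z_s)$ and $\gamma W(x)=\gamma_s(x)W(z'_s)$. By \eqref{close}, these are within $e^{Ck^6}\theta^{k^{20}}\le e^{-k^{19}}$ of each other.
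\end{proof}

\begin{proof}[Proof of Proposition \ref{confined}]
Since $n\ge3$, local rigidity lets us conjugate $\Gamma$ so that its matrix entries lie in a number field \cite[Chapters VI and VII]{Rag72}. We show that $W=W(x)$ is then defined over $\overline\Q$ for almost every $x$.

Let $\gamma$ be given by Lemma \ref{loops}. It is loxodromic, and its translation length is bounded below independently of $\gamma$. So it is conjugate into $K_0A$ by an element of norm at most $e^{Ck^6}$. One of two fixed null directions in $W$ is at a definite distance from the repelling point of $\gamma$. Its image under $\gamma^{k^{10}}$ is within $\exp(Ck^6-k^{10}/C)$ of the attracting point. On the other hand,
\[
\dist(\gamma^{k^{10}}W,W)\le\exp(Ck^{16}-k^{19}).
\]
The same applies to $\gamma^{-1}$. So for large $k$, both fixed points of $\gamma$ are within $e^{-k^9}$ of $W$.

Recall that $\Gamma$ acts on $\partial\Hy^n$ as a convergence group \cite{Tuk94}. Consequently, for $\xi\in\partial\Hy^n$ and $\eps>0$, there is a neighborhood $O$ of $\xi$ such that every $\gamma\ne1$ with $\gamma O\cap O\ne\emptyset$ has a fixed point within $\eps$ of $\xi$. Choose a basis of $W$ in the support of $\nu_x^+$, and apply this to each basis vector with a small fixed $\eps$. For every large $k$ we obtain fixed points which span a subspace $W_k$, of the same dimension as $W$, with
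\[
\dist(W_k,W)\le Ce^{-k^9}.
\]

A fixed point of $\gamma$ is an eigenline for a simple eigenvalue, so it is algebraic, of bounded degree and of logarithmic height $O(|\gamma|)$. Thus the Pl\"ucker coordinates of $W_k$ have bounded degree and logarithmic height $O(k^6)$. Liouville's inequality \cite{BG06} shows that either $W_k=W_{k+1}$ or $\dist(W_k,W_{k+1})\ge e^{-Ck^6}$. For large $k$ only the first is possible. Hence $W=W_k$ is defined over $\overline\Q$.

So $W(x)$ takes only countably many values, and it equals some $W_0$ on a set of positive measure. Let $\cP=W_0\cap\Hy^n$. For almost every $x$ in this set, Poincar\'e recurrence and \eqref{equiv} give $\gamma_t(x)\in\Gamma_\cP$ for infinitely many positive and infinitely many negative $t$. The elements $\gamma_t(x)$ move a base point of $\Hy^n$ towards $\xi^\pm(x)$ as $t\to\pm\infty$. Thus both $\xi^+(x)$ and $\xi^-(x)$ lie in the limit set of $\Gamma_\cP$. This limit set carries a measure $\nu^+_x$ without atoms, so $\Gamma_\cP$ is non-elementary. By ergodicity, the image of $\mu$ is confined.
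\end{proof}

\subsection{Several measures of maximal entropy}\label{s.several}
We turn to Theorem \ref{several}. After conjugating $\Gamma$, we may assume that the submanifold comes from $\cP=W\cap\Hy^n$, where $W$ is spanned by $e_\pm$ and $e_1,\dots,e_m$. Let $G_\cP$ be the stabilizer of $W$ in $G$. Then $Y=\Gamma\backslash\Gamma G_\cP$ is a compact invariant submanifold of $X$. The flow on $Y$ is a compact group extension of the geodesic flow of $\Gamma_\cP\backslash\cP$, so its entropy is $m$.

Let $\Pi$ be the orthogonal projection onto $W^\perp$, and put
\[
v^\pm(g)=\Pi ge_\pm,\qquad v^0(g)=(\Pi ge_1,\dots,\Pi ge_m).
\]
The norms of these vectors are invariant under left multiplication by $G_\cP$. When their maximum is small, it is comparable to the distance from $g$ to $G_\cP$. The flow multiplies $v^\pm$ by $e^{\pm t}$ and leaves $v^0$ unchanged.

Let $Y_1,\dots,Y_J$ be the right translates of $Y$ by rotations through distinct small angles in the plane of $e_m$ and $e_{m+1}$. They are invariant and disjoint. Near $Y_i$ we use the same coordinates, after undoing the rotation. Put $Y'=\bigcup Y_i$.

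\begin{lem}\label{freeze}
For $0<\beta<m$ there is $\Lambda>0$ such that every invariant measure $\nu$ of the frame flow satisfies
\[
h_\nu\le m+\Lambda\int\dist(y,Y')^\beta\,d\nu(y).
\]
\end{lem}

\begin{proof}
Put $a=a_{\log2}$ and $f=\dist(\cdot,Y')^\beta$. Let $\cN$ be the neighborhood of $Y'$ where $|v^-|$, $|v^0|$ and $|v^+|$ are at most $\eps$. We fix $\eps$ so small that the corresponding neighborhoods of distinct lifts of the $Y_i$ to $G$ are disjoint, even when enlarged by a large factor. Let $Q\subset\R^{n-1}$ be a cube with side much smaller than $\eps$. For $y\in X$ and $\Lambda\ge1$ define
\[
\mathcal Z_N(y)=\sum_{Q'}\ \sup_{b\in Q'}\ \exp\Big(-\Lambda\sum_{t<N}f(yu^+(b)a^t)\Big),
\]
where $Q'$ runs over the dyadic subcubes of $Q$ of generation $N$. We claim that $\mathcal Z_N(y)\le CN2^{mN}$ when $\Lambda$ is large.

A \emph{stay} of $b$ is a maximal interval of times $t\in[0,N)$ with $yu^+(b)a^t\in\cN$. During a stay the orbit remains near one lift of one $Y_i$, and $v^0$ is constant. The \emph{depth} of a stay of length $\ell$ is the largest $k\le\ell$ with $|v^0|\le2^{-k}\eps$. The \emph{itinerary} of $b$ records its stays, and the depths of those which begin at a positive time. We count the cubes which contain a point with a given itinerary.

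Suppose that a stay of length $\ell$ and depth $k$ begins at time $t>0$. Consider a cube of generation $t$ containing a point with this itinerary, and let $g$ be a lift of its frame at time $t$. At the previous time the frame was outside $\cN$, while $|v^0|$ and $|v^+|$ were no larger. Hence $|v^-(g)|>\eps/2$. The other frames from this cube are $gu^+(b)$ with $b$ small, and they are near the same lift. By \eqref{unip},
\begin{align*}
\Pi gu^+(b)e_i&=\Pi ge_i+b_iv^-(g)\qquad(1\le i\le m),\\
v^+(gu^+(b))&=v^+(g)+\Pi gb+\tfrac12|b|^2v^-(g).
\end{align*}
If $gu^+(b)$ has the same stay and depth, the first formula gives $|b_i|\le C2^{-k}$ for $i\le m$. The second quantity must be at most $C2^{-\ell}$, and $\Pi g$ is close to an isometry on $W^\perp$. So $(b_{m+1},\dots,b_{n-1})$ is within $C2^{-\ell}$ of a Lipschitz function of $(b_1,\dots,b_m)$. Therefore at most $C2^{m(\ell-k)}$ subcubes of generation $t+\ell$ contain a point with the given itinerary. For a stay beginning at time $0$, the second formula alone gives the bound $C2^{m\ell}$. At a time outside $\cN$ we use the trivial bound $2^{n-1}$.

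A time outside $\cN$ contributes a factor of at most $e^{-\Lambda/C}$ to the weight. A stay of depth $k<\ell$ contributes at most $\exp(-\Lambda\ell2^{-\beta k}/C)$. After dividing by $2^m$ for each unit of time, the total contribution of all possible lengths and depths of one stay is at most
\[
C\sum_{\ell\ge1}\Big(2^{-m\ell}+\sum_{k<\ell}2^{-mk}e^{-\Lambda\ell2^{-\beta k}/C}\Big)\le C\Big(1+\sum_{k\ge0}2^{(\beta-m)k}\Big)=:B.
\]
The number $B$ is finite because $\beta<m$, and it does not depend on $\Lambda$. An itinerary consists of a possible initial stay followed by a sequence of pieces. Each piece is one time outside $\cN$, possibly followed by a stay. The normalized contribution of all choices of one piece is at most $2^{n-1-m}e^{-\Lambda/C}(1+B)$, which is less than $\frac12$ for large $\Lambda$. The initial stay contributes at most $CN$. Summing the geometric series proves the claim.

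Given $\delta>0$, there is a finite set of points $y$ such that every point of $X$ has the form $yu^+(b)p$, with $b\in Q$ and with $p\in U^-K_0A$ of size at most $\delta$. The conjugates $a^{-t}pa^t$ have size at most $C\delta$ for $t\ge0$. Choosing one point in each cube of generation $N+O_\delta(1)$ thus gives an $(N,C\delta)$-spanning set of weight $O_\delta(N2^{mN})$. So the pressure of $-\Lambda f$ for the map $a$ is at most $m\log2$. The variational principle gives the lemma, with $\Lambda/\log2$ in place of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{several}]
Let $f$ be a continuous function which vanishes on $Y'$ and satisfies $f\ge\dist(\cdot,Y')^\beta$. Put $\rho=1+2\Lambda f/m$. By Lemma \ref{freeze}, every invariant $\nu$ satisfies
\[
h_\nu\le m\int\rho\,d\nu-\Lambda\int f\,d\nu.
\]
Thus $h_\nu/\int\rho\,d\nu\le m$, with equality exactly when $\nu(Y')=1$ and $h_\nu=m$. Each $Y_i$ carries such a measure, and $\rho=1$ on $Y'$. By \S\ref{s.time}, these measures are the MMEs of the time change.

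It remains to choose $f$. Increasing $\beta$ if necessary, we may assume that it is not an integer. We can then take $f$ equal to $\dist(\cdot,Y')^\beta$ near $Y'$ and smooth elsewhere, which is of class $C^\beta$. If $m\ge3$, take $\beta=2$ instead. By Cartan's theorem \cite{Car57}, the compact analytic submanifold $Y'$ is the common zero set of finitely many real-analytic functions whose differentials span its conormal bundle. A large multiple of the sum of their squares is a real-analytic choice of $f$.
\end{proof}

\end{document}
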